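\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fg{\mathfrak g}
\def\fh{\mathfrak h}\def\fj{\mathfrak j}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\sE{\mathsf E}\def\sV{\mathsf V}\def\sF{\mathsf F}
\def\b{\beta}\def\g{\gamma}\def\d{\delta}\def\l{\lambda}\def\th{\theta}\def\e{\varepsilon}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\pr}{pr}
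\DeclareMathOperator{\co}{co}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\WF}{WF}\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\def\labelenumi{{\rm(\roman{enumi})}}

\begin{document}
\title{Degenerate Whittaker models of supercuspidal representations\\ of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a symplectic, unitary or orthogonal group over a $p$-adic field with $p$ odd, we compute the local character expansion of every supercuspidal representation from its type, wildly ramified types included. This decides whether the representation is generic and, when it is not, which maximal degenerate Whittaker models it has.
\end{abstract}

\section*{Introduction}

Let $G$ be a classical group over a $p$-adic field, with $p$ odd. Its supercuspidal representations are induced from the types of Stevens~\cite{S5}, and for $G=\Sp_4(F)$ Blondel and Stevens~\cite{BS} read genericity off the type. A representation which is not generic still has degenerate Whittaker models. By M\oe glin and Waldspurger~\cite{MW}, the maximal ones and their dimensions are given by the coefficients of the local character expansion, and genericity concerns only the coefficients of the regular orbits. The aim of this paper is to obtain all the coefficients from the type, in any rank and for every odd~$p$.

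Earlier work, as far as we know, is confined to tame ramification. For large $p$, Murnaghan~\cite{Mu} and Kim--Murnaghan~\cite{KM} expressed characters near the identity through Fourier transforms of orbital integrals, Spice~\cite{Sp} computed such expansions for tame supercuspidal representations, and Nevins~\cite{Ne} and Tsai~\cite{Ts} drew consequences for wave-front sets. For genericity alone, after DeBacker--Reeder~\cite{DR}, Ohara and Tsai~\cite{OT} have given a reduction to depth zero for tame groups when $p$ is odd and prime to the order of the Weyl group. For a fixed $p$, these hypotheses exclude all classical groups of large rank.

Here is the result. A supercuspidal representation $\pi=\cInd_J^G(\kappa\otimes\sigma)$ is built from a skew semisimple stratum, with element $\b$, and from a cuspidal representation $\sigma$ of a finite reductive group. The same $\sigma$ gives a depth zero representation $\pi_0$ of the centralizer $G_\b$. If $\sum_\cO c_\cO(\pi_0)\hat\mu_\cO$ is the local character expansion of $\pi_0$, we prove that
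$$
\Theta_\pi(\exp X)=\sum_\cO c_\cO(\pi_0)\,\hat\mu_{\b+\cO}(X)\qquad\text{for $X$ near $0$,}
$$
where $\mu_{\b+\cO}$ is a normalized invariant measure on the $G$-orbit of $\b+\cO$. Theorem~\ref{main} gives such a formula for every irreducible representation of $G$. We draw the following consequences in \S\ref{S5}.
\begin{itemize}
\item If $G_\b$ is compact, the wave-front set of $\pi$ is the asymptotic cone of the orbit of $\b$.
\item For $\Sp_{2N}(F)$, genericity for a given Whittaker datum comes down to $N$ quadratic equations and the genericity of $\pi_0$.
\item For $\Sp_4(F)$, the fourth family of \cite{BS} contains generic representations, contrary to \cite[Theorem 2.1]{BS}. We give the correct condition. (All references to \cite{BS} are to the arXiv version.)
\item One would expect the wave-front set of $\pi$ to be, in general, the asymptotic cone of $\b$ plus the wave-front set of $\pi_0$. One inclusion holds, but the other fails for $\Sp_6(F)$, for every odd $p$.
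\end{itemize}

For small $p$ there is no logarithm turning a semisimple character into the linear form defined by~$\b$. We therefore compare numbers rather than characters. On one side are the multiplicities in $\pi$ of certain characters of compact subgroups, and on the other the volumes of certain cosets in the Lie algebra. Both satisfy the same linear relations (\S\ref{S3}), and these relations determine them from their values at small levels (\S\ref{S4}). The device of lowering the level by moving in the building along a Dynkin cocharacter belongs to Waldspurger, Barbasch--Moy and DeBacker \cite{Wa,BM,De}, and it also underlies Tsai's algorithm~\cite{Ts}. What we add is the passage through the critical levels of a defining sequence of $\b$, where the successive fields need not commute with each other and no Jordan decomposition is available in the reduction.

Some limits should be stated. Unlike \cite{BS}, we assume characteristic zero, and we say nothing for $p=2$. In the orthogonal case we work with the full orthogonal group. The formula is an identity of germs, whereas the tame results hold on explicit neighbourhoods. Finally, it reduces the problem to depth zero and to orbital integrals on the Lie algebra; we do not give closed formulae for those.

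\section*{Notation}

Let $F_0$ be a finite extension of $\mathbb Q_p$, $p\ne2$, with uniformizer $\varpi$, of valuation $1$. Let $F$ be $F_0$ or a quadratic extension, and $(V,h)$ a nondegenerate hermitian or skew-hermitian space for $F/F_0$. Put $A=\End_F(V)$, with adjoint involution $a\mapsto\bar a$. Let $G$ be the isometry group and $\fg=\{a:\bar a=-a\}$. We fix a character $\psi$ of $F_0$ of conductor $(\varpi)$ and put $\la a,b\ra=\tr_{F/F_0}\tr(ab)$ and $\psi_c(g)=\psi\la c,g-1\ra$. For a lattice $L$ in $\fg$, $L^*$ is its dual in $\fg$ for $\psi\la\,,\ra$.

A point $y$ of the building is a self-dual lattice function, or equivalently a valuation, on $V$. It defines lattices $\fa_t(y)\supseteq\fa_{t+}(y)$ in $A$ for $t\in\mathbb R$. We put $\fg_t=\fa_t\cap\fg$ and, for $t>0$ or $t=0+$, $P_t=(1+\fa_t)\cap G$, omitting $y$ when possible. We write $-s+$ for $(-s)+$, so that $\fg_s^*=\fg_{-s+}$. The graded space $\sV_y=\bigoplus_ty(t)/y(t+)$ is a hermitian module over the graded field $\sF=\gr F$, and $\gr A=\End_\sF(\sV_y)$.

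For $\g\in\fg$ semisimple, put $E=F[\g]$. Let $A^\g$, $G_\g$, $\fb$ be the centralizers of $\g$ in $A$, $G$, $\fg$, let $\fm=[\g,\fg]$, and let $\pr:A\to A^\g$ be the orthogonal projection. The building $\cB(\g)$ of $G_\g$ is the set of $y$ which are $\mathfrak o_E$-lattice functions. We put $\fb_t=\fb\cap\fa_t$ and $B_t=G_\g\cap P_t$. Objects attached to a second element $\g'$ carry a prime.

An apartment $\cA$ of $\cB(\g)$ is the set of points split by a decomposition $V=\bigoplus_{|k|\le m}W_k$ into $E$-submodules. Here $W_k$ is simple for $k\neq0$, $h$ pairs $W_k$ only with $W_{-k}$, and $W_0$ has no non-zero totally isotropic submodule. If $\l$ is a self-dual grading $V=\bigoplus V(a)$ which splits $y$, then $y+\e\l$ is obtained by raising the valuation by $\e a$ on $V(a)$.

The spaces $\fg,\fb,\fm$ carry their self-dual measures, and Haar measures on $G$ and $G_\g$ are normalized by $\vol P_s=\vol\fg_s$ and $\vol B_s=\vol\fb_s$. Duality gives, for any lattice $L$ in $\fg$,
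\begin{equation}
\vol(L^*\cap\fm)=\vol(L\cap\fb)/\vol(L).\tag{V}
\end{equation}
If an automorphism $g$ is congruent to $1$ modulo a (topologically) nilpotent ideal stable under the involution, then $g(\bar gg)^{-1/2}$ is an isometry, as $p\neq2$. We call this \emph{correcting} $g$. If $g$ conjugates one skew operator to another, so does its correction.

\section{Generalities on Whittaker models}\label{S1}

Every orbit in $\fg$ carries an invariant Radon measure~\cite{Ra}. We fix one, $\mu_\cO$, on each nilpotent orbit $\cO$, and write $\hat\mu(X)=\int\psi\la Z,X\ra\,d\mu(Z)$. By Harish-Chandra~\cite{HC}, for $\pi$ irreducible and $\mu$ an invariant measure on an orbit, there are constants such that, near $0$,
$$
\Theta_\pi\circ\exp=\sum_\cO c_\cO(\pi)\hat\mu_\cO,\qquad\hat\mu=\sum_\cO c_\cO(\mu)\hat\mu_\cO .
$$
The wave-front set $\WF(\pi)$ is the $p$-adic closure of the union of the $\cO$ with $c_\cO(\pi)\ne0$. By~\cite{MW}, its maximal orbits are the maximal orbits for which $\pi$ has a degenerate Whittaker model. For such an orbit, $c_\cO(\pi)$ is the dimension of the space of Whittaker functionals, up to a positive factor depending only on $\mu_\cO$. (In the orthogonal case, restrict first to the special orthogonal group.) For $\cO$ regular we thus have $c_\cO(\pi)\ge0$, and we call $\pi$ \emph{generic for $\cO$} if $c_\cO(\pi)>0$.

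The asymptotic cone $\AC(Y)$ of $Y\in\fg$ is the set of limits of sequences $t_k^2g_kYg_k^{-1}$, with $g_k\in G$ and $t_k\to0$ in $F_0^\times$. The next two lemmas are well known.

\begin{Lemma}\label{cone}
Let $\mu$ be an invariant measure on the orbit of $Y$. Then $\AC(Y)$ is the closure of the union of the $\cO$ with $c_\cO(\mu)\ne0$, and $c_\cO(\mu)>0$ if $\cO$ is maximal in $\AC(Y)$.
\end{Lemma}

\begin{proof}
For $f\in C_c^\infty(\fg)$ and $t$ small, $\mu(f(t^2\,\cdot))=\sum c_\cO(\mu)|t|^{-\dim\cO}\mu_\cO(f)$. Take for $f$ the characteristic function of a small neighbourhood of a point which lies either outside that closure or in one of its maximal orbits.
\end{proof}

For $G=\Sp_{2N}(F)$ and $a\in F^\times$, let $\cO_a$ be the regular nilpotent orbit of those $n$ for which $h(v,n^{2N-1}v)=a$ for some $v$.

\begin{Lemma}\label{kostant}
We have $\cO_a\subset\AC(Y)$ if and only if some $v\in V$ satisfies $h(v,Y^jv)=a\,\d_{j,2N-1}$ for $0\le j\le2N-1$.
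\end{Lemma}

\begin{proof}
Given $v$, the flag spanned by $v,Yv,\dots$ is self-dual. Split it by a self-dual grading $\l$ with weights $1-2N,3-2N,\dots$ Then $Y$ is an element $n\in\cO_a$ of degree $2$ plus terms of lower degree, so $t^2\Ad(\l(t^{-1}))Y\to n$. Conversely, the equations are trivial for even $j$, and for $Y=n\in\cO_a$ they have a solution at which the $N$ odd ones have independent differentials. So they are soluble for all $Y$ near $n$. Solubility is unchanged by conjugation and by $Y\mapsto t^2Y$.
\end{proof}

\section{The representations of $G$}\label{S2}

\subsection{Semisimple characters}\label{facts}

We call $\g\in\fg$ \emph{admissible} if there is a self-dual semisimple stratum $[\Lambda,\ell,0,\g]$ in the sense of \cite{S4,MS}. We put $r=r(\g)=-k_0(\g,\Lambda)/e(\Lambda|\mathfrak o_{F_0})>0$, with $r(0)=\infty$. The facts (F1)--(F5) below are quoted from the literature, where points and levels are rational. The lattices involved are constant on the facets of a locally finite arrangement of rational hyperplanes in $\cA\times\mathbb R$, so we may take them real.

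\medskip\noindent{\bf(F1)} (\cite[\S\S1.3--1.4]{BK}, \cite[\S3.1]{S4}, \cite[\S6]{SS}, \cite[Lemma 3.1]{MS}.) There is $\xi=\bar\xi\in E^\times$ such that the tame corestriction $\co=\xi\pr$ satisfies $\co(\fa_t)=\fa_t\cap A^\g$ for all $t$ and $y\in\cB(\g)$. Moreover $\fa_t\cap[\g,A]\subset[\g,\fa_{t+r}]$. If $\g\ne0$, then for each rational $y$ there is an admissible $\g'$ with $r(\g')>r$, $y\in\cB(\g')$ and $\g-\g'\in\fa_{-r}(y)$.

\medskip
We need $\g'$ to serve for a whole apartment. The proof of the following is in \S\ref{A1}.

\begin{Lemma}\label{approx}
Given an apartment $\cA$ of $\cB(\g)$, one can choose $\g'$ preserving each $W_k$, so that $\cA\subset\cB(\g')$ and $\g-\g'\in\fa_{-r}(y)$ for all $y\in\cA$.
\end{Lemma}

We call such a $\g'$ an \emph{approximation} of $\g$ along $\cA$.

\medskip\noindent{\bf(F2)} (\cite[\S3.2]{S4}.) Put $\fh(0,y)=\fj(0,y)=\fa_{0+}(y)$ and, for $\g\ne0$ and $y\in\cA$,
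$$
\fh(\g,y)=(\fa_{0+}\cap A^\g)+(\fh(\g',y)\cap\fa_{r/2+}),\qquad\fj(\g,y)=(\fa_{0+}\cap A^\g)+(\fj(\g',y)\cap\fa_{r/2}).
$$
These define groups $H^1=(1+\fh)\cap G$ and $J^1=(1+\fj)\cap G$. Put $H_s=H^1\cap P_s$ and $J_s=J^1\cap P_s$. For $s>r/2$, the group $H_s$ is the same for $\g$ and $\g'$. It follows from these formulae that, for $t>0$ and $(y',s)$ close enough to $(y,t)$ in $\cA\times\mathbb R$,
\begin{equation}\label{near}
H_{t+}(y)\subset H_{s+}(y')\subset H_s(y')\subset J_t(y).
\end{equation}
Likewise $H^1(y)\subset H_s(y')$ and $J_{r/2}(y')\subset J^1(y)$ for $s>0$ and $(y',s)$ close to $(y,0)$.

\medskip\noindent{\bf(F3)} (\cite[\S3]{S4}, \cite[\S5]{S5}, \cite[\S2]{KS}.) By transfer, a self-dual semisimple character belongs to a $G_\g$-equivariant \emph{family} $\th=(\th_y)_{y\in\cB(\g)}$ of characters of the groups $H^1(y)$, any two of which agree where both are defined. The groups have Iwahori decompositions with respect to $\bigoplus W_k$, and the characters are trivial on the unipotent parts. There is a family $\th'$ for $\g'$ with $\th_y=\th'_y\psi_{\g-\g'}$ on $H_{r/2+}(y)$ for $y\in\cA$. (At one point this is part of the definition, and the Iwahori decompositions carry it to the others.) For $\g=0$ the family is trivial.

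\medskip\noindent{\bf(F4)} (\cite[Lemma 3.17, Proposition 3.28]{S4}, \cite[Lemma 2.5]{MS}.) The group $J^1$ normalizes $\th_y$, the quotient $J^1/H^1$ is abelian, and $\th_y([\,\cdot,\cdot\,])$ is a nondegenerate pairing on it. We write $\eta_y$ for the irreducible representation of $J^1(y)$ containing $\th_y$. Also $(\fh\cap\fg)^*\cap\fm=[\g,\fj\cap\fg]$.

\medskip\noindent{\bf(F5)} For $0<s<r$ there is a subgroup $\Gamma_s(y)$ of $P_{0+}(y)$, normalizing $H_s(y)$ and $\th_y|H_{s+}$, such that $z\mapsto\th_y^z/\th_y$ maps $\Gamma_s(y)$ onto the group of characters of $H_s/B_sH_{s+}$. The set of $g\in G$ intertwining $\th_{y_1}|H_{s+}$ with $\th_{y_2}|H_{s+}$ is $\Gamma_s(y_2)G_\g\Gamma_s(y_1)$. The last statement also holds for $s=0$, with $\Gamma_0=J^1$.

The first statement combines the conjugation formula and the exact sequence of \cite[\S\S3.1, 3.3]{BK}, extended to semisimple strata in \cite[\S3]{S4} and \cite[\S9]{SS}. For the second see \cite[\S5.2]{Sk} in $A^\times$; one passes to $G$ by taking fixed points, as in \cite[Theorem C]{KS}, which is the case $s=0$.

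\subsection{The supercuspidal representations}\label{cusp}

Every irreducible representation of $G$ contains some $\th_y$, for some admissible element $\b$ \cite[\S8]{Da}. The supercuspidal ones are obtained as follows~\cite{S5,KS}.

Suppose that each field factor of $F[\b]$ is stable under the involution. Let $x\in\cB(\b)$ have stabilizer $G_{\b,x}$ in $G_\b$, and suppose that the reductive quotient $G_{\b,x}/B_{0+}(x)$ has anisotropic connected centre. Put $J=G_{\b,x}J^1(x)$. For $y$ close to $x$, there is a unique extension of $\eta_x$ to $B_{0+}(y)J^1(x)$ which induces to the same irreducible representation of $P_{0+}(y)$ as $\eta_y$. A \emph{$\b$-extension} $\kappa$ is a representation of $J$ restricting to all these extensions \cite[\S\S3--4]{S5}. For $\sigma$ an irreducible cuspidal representation of $G_{\b,x}/B_{0+}(x)$, put
$$
\pi=\cInd_J^G(\kappa\otimes\sigma),\qquad\pi_0=\cInd_{G_{\b,x}}^{G_\b}\sigma .
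$$
Both are irreducible and supercuspidal, $\pi_0$ has depth zero, and every supercuspidal representation of $G$ is such a $\pi$. (The full orthogonal group is deduced from the special one by Clifford theory.)

\subsection{The main theorem}

Let $\b$ be admissible and put $D=|\det_{F_0}(\mathrm{ad}\,\b\,|\,\fm)|$. For $\cO$ a nilpotent $G_\b$-orbit in $\fb$, define
$$
\mu_{\b+\cO}(f)=D^{1/2}\int_{G/G_\b}\int_\cO f\big(g(\b+n)g^{-1}\big)\,d\mu_\cO(n)\,dg .
$$
Fourier transforms on $\fb$ are taken with respect to the restriction of $\psi\la\,,\ra$.

\begin{Theorem}\label{main}
Let $\pi$ be an irreducible representation of $G$ containing a member of a family $\th$ of semisimple characters attached to $\b$.
\begin{enumerate}
\item There are unique constants $a_\cO$, indexed by the nilpotent $G_\b$-orbits in $\fb$, such that for all $y\in\cB(\b)$, $0<s<r(\b)/2$ and $c\in\fg_{-s}(y)$, the multiplicity of $\th_y\psi_c$ in $\pi|H_s(y)$ is
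$$
\dim\eta_y\cdot\sum_\cO a_\cO\,\mu_\cO\big(\pr(c+\fg_{-s+}(y))\big).
$$
\item Near $0$ we have $\Theta_\pi\circ\exp=\sum_\cO a_\cO\,\hat\mu_{\b+\cO}$.
\item If $\pi$ is supercuspidal, as in \S\ref{cusp}, then $a_\cO=c_\cO(\pi_0)$.
\end{enumerate}
\end{Theorem}

The proof takes up \S\S\ref{S3}--\ref{S4}, with one algebraic statement deferred to the appendix.

\section{Multiplicities and volumes}\label{S3}

\subsection{Systems}

Fix an admissible $\g$ and a family $\th$. A \emph{test} of level $s$ is a triple $(y,s,X)$ with $y\in\cB(\g)$ and $X\in\fb_{-s}(y)/\fb_{-s+}(y)$. We view $X$ both as a coset and as an endomorphism of $\sV_y$. For $s>0$, let $\chi_X$ be the restriction of $\psi_c$ to $B_s(y)$, for any $c\in\fg_{-s}(y)$ with $\co(c)\in X$. Then $X\mapsto\chi_X$ is a bijection onto the characters of $B_s/B_{s+}$.

If $(y',s)$ is close to $(y,t)$ in $\cA\times\mathbb R$, then $\fb_{-t+}(y)\subset\fb_{-s+}(y')\subset\fb_{-s}(y')\subset\fb_{-t}(y)$. A \emph{system} on an interval $I$ is a $G_\g$-invariant function $\nu$ on the tests with level in $I$ such that, for each $(y,t)$ and all $(y',s)$ close enough to it,
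\begin{equation}\label{add}
\nu(y',s,X')=\sum_{X\subset X'}\nu(y,t,X).
\end{equation}
It is \emph{nilpotent} if it vanishes whenever $X$ is not nilpotent.

Let $\pi$ be an admissible representation, and write $m(K,\chi)$ for the multiplicity in $\pi$ of a character $\chi$ of a compact open subgroup $K$. For $0<s<r$, put
$$
\nu^\pi_\g(y,s,X)=\frac{\vol H_{s+}(y)}{\vol B_{s+}(y)}\;m\big(B_s(y)H_{s+}(y),\,\th_y\chi_X\big).
$$

There is an \emph{additive setting} parallel to this one. Let $\mu$ be an invariant distribution on $\fg$. Replace $H_s$ and $J_s$ by $\fg_s$, $B_s$ by $\fb_s$, $G_\g$ by $\fb$ in intersections, $\th_y$ by $\psi\la\g,\cdot\ra$ and $\psi_c$ by $\psi\la c,\cdot\ra$. For a lattice $K$ and $\chi=\psi\la Z,\cdot\ra$, put $m(K,\chi)=\mu(Z+K^*)$. The same formula then defines $\nu^\mu_\g$, for all real $s<r$. Property (F5) holds in this setting too. Indeed, for $M$ large, the group $H_{s+M}$ attached to $\varpi^{-M}\g$ is $P_{s+M}$, and its semisimple characters restrict there to $\psi_{\varpi^{-M}\g}$; so (F5) for $\varpi^{-M}\g$ is the additive statement for $\g$.

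In the rest of this section, $\nu_\g$ stands for either $\nu_\g^\pi$ or $\nu_\g^\mu$.

\begin{Lemma}\label{trace}
Let $H_{s+}(y)\subset K\subset J_s(y)$ and let $\chi$ be a character of $K$ extending $\th_y|H_{s+}$. Then
$$
\vol(K)\,m(K,\chi)=\vol(K\cap G_\g)\sum_X\nu_\g(y,s,X),
$$
the sum being over those $X$ for which $\th_y\chi_X=\chi$ on $K\cap G_\g$.
\end{Lemma}

\begin{proof}
For $k\in J_s$, let $\tau(k)$ be the trace of $k$ on the $\th_y$-isotypic space of $H_{s+}$. In the additive setting, put $\tau(k)=\int_{\g+\fg_{-s}}\psi\la Z,k\ra\,d\mu(Z)$. Then $\vol(K)m(K,\chi)=\int_K\chi^{-1}\tau$.

The function $\tau$ transforms by $\th_y$ under $H_{s+}$. It is invariant under conjugation by $J^1$ and, on $H_s$, by $\Gamma_s$. If $k\notin B_sH_{s+}$, there is $z$ in one of these groups with $[z,k]\in H_{s+}$ and $\th_y([z,k])\ne1$: use (F4) if $k\notin H_s$, and (F5) otherwise. Only the second case arises additively. Hence $\tau(k)=0$.

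We may therefore replace $K$ by $K_0=(K\cap B_s)H_{s+}$, whose volume is $\vol(K\cap B_s)\vol H_{s+}/\vol B_{s+}$. Finally $m(K_0,\chi)$ is the sum of the multiplicities of the extensions of $\chi|K_0$ to $B_sH_{s+}$.
\end{proof}

\subsection{Changing the level and the stratum}

We consider two situations together, with $\cA$ an apartment of $\cB(\g)$ and $\d=\co'(\g-\g')$:
\begin{itemize}
\item[(a)] $\g'=\g$, $\th'=\th$, and $t$ is any level less than $r(\g)$, so that $\d=0$;
\item[(b)] $\g'$ is an approximation of $\g$ along $\cA$, $\th'$ is as in (F3), and $t=r(\g)$.
\end{itemize}

\begin{Proposition}\label{relation}
Let $y\in\cA$, let $(y',s)\in\cA\times\mathbb R$ be close enough to $(y,t)$, with $s<r(\g)$, and let $c\in\fg_{-s}(y')$. Then
$$
\vol B_s(y')\cdot\nu_\g(y',s,\co(c))=\vol B'_s(y')\cdot\sum_X\nu_{\g'}(y,t,X),
$$
where $X$ runs over the cosets of $\fb'_{-t+}(y)$ in $\d+\co'(c)+\fb'_{-s+}(y')$. In particular, by case {\rm(a)}, $\nu_\g$ is a system.
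\end{Proposition}

\begin{proof}
The group $K=H_s(y')$ is the same for $\g$ and $\g'$, and it carries the character $\chi=\th_{y'}\psi_c=\th'_{y'}\psi_{\g-\g'+c}$. Lemma~\ref{trace} for $\g$ at $(y',s)$ shows that $\vol(K)m(K,\chi)$ is the left-hand side. Now $\g-\g'+c\in\fg_{-t}(y)$, and $\th'_{y'}$ agrees with $\th'_y$ where both are defined. By \eqref{near}, we can thus apply Lemma~\ref{trace} for $\g'$ at $(y,t)$. Since $K\cap G_{\g'}=B'_s(y')$, this gives the right-hand side.
\end{proof}

\subsection{Supports}\label{supports}

Now let $\pi$ be irreducible and contain $\th_{y_0}$, with $y_0\in\cB(\b)$ rational. Applying Lemma~\ref{approx} repeatedly, we get elements $\g_d=\b,\g_{d-1},\dots,\g_0=0$ and apartments $y_0\in\cA_d\subset\cA_{d-1}\subset\cdots$, with $\g_j$ an approximation of $\g_{j+1}$ along $\cA_{j+1}$. We also get families $\th^j$, related as in (F3). Put $r_j=r(\g_j)$ and $r_{d+1}=0$, and abbreviate $\nu_{\g_j}$ to $\nu_j$. Let $\mu$ be any linear combination of the $\mu_{\b+\cO}$.

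\begin{Lemma}\label{support}
Suppose that $\nu_j(y,s,X)\ne0$, where $r_{j+1}\le s<r_j$, or $j=d$ and $s$ is any level at which $\nu_d$ is defined. Write $\co$ and $\fb$ for the objects attached to $\g_j$. Then $X$ meets a $G_{\g_j}$-conjugate of $X_0=\co(\b-\g_j)+\fb_{-s+}(y_0)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{trace}, a character $\th^j_y\psi_c$ of $H_s(y)$ with $\co(c)\in X$ has non-zero multiplicity. Some $g\in G$ intertwines it with the character $\th^j_{y_0}\psi_{\b-\g_j}$ of $H_s(y_0)$. For $\pi$, this is because both occur in an irreducible representation. For $\mu$, it is because each element $\b+n$, with $n$ nilpotent, has $G_\b$-conjugates arbitrarily close to $\b$.

By (F5), $g=z_2bz_1$ with $b\in G_{\g_j}$, and conjugation by the $z_i$ does not change the restrictions of our characters to the groups $B_s$. Since $b$ intertwines $\th^j_{y_0}$ with $\th^j_y$, it intertwines $\chi_{X_0}$ with $\chi_X$. By duality, $bX_0b^{-1}$ meets $X$.
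\end{proof}

Note that $X_0=\fb_{-s+}(y_0)$ unless $j<d$ and $s=r_{j+1}$. In that case $X_0$ is the coset of $\co(\g_{j+1}-\g_j)$, the element $\d$ of situation (b).

\section{Proof of the main theorem}\label{S4}

\subsection{Descent}

The following statement is proved in \S\ref{A4}.

\begin{Proposition}\label{descent}
In situation {\rm(a)} or {\rm(b)}, let $y_0\in\cA$ and let $(y,t,X)$ be a test for $\g'$.
\begin{enumerate}
\item If $X$ meets a $G_{\g'}$-conjugate of $\fb'_{-t+}(y_0)$, then $X$ is nilpotent.
\item In situation {\rm(a)} suppose that $X$ is nilpotent, and in situation {\rm(b)} that $X$ meets a $G_{\g'}$-conjugate of $\d+\fb'_{-t+}(y_0)$. After conjugation by $G_{\g'}$, we have $y\in\cA$ and there is a self-dual $\mathbb Z$-grading $\l$ of $V$, constant on each $W_k$, with the following properties. The coset $X$ contains $\d+\co'(c)$ for some $c\in\fg_{-t}(y)$ whose components have degree at least $2$. Every element of $\fb'_{-t}(y)/\fb'_{-t+}(y)$ which differs from $X$ in degrees at least $3$ only is conjugate to $X$ under the stabilizer of $y$ in $G_{\g'}$.
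\item In situation {\rm(a)}, moreover, $X^a$ induces a bijection $\sV_y(-a)\to\sV_y(a)$ for all $a\ge0$.
\end{enumerate}
\end{Proposition}

Put $y'=y+\e\l$ and $s=t-2\e$, with $\e>0$ small. Then $c\in\fg_{-s}(y')$, and $\fb'_{-s+}(y')/\fb'_{-t+}(y)$ is exactly the part of degree at least $3$. So all the terms of the sum in Proposition~\ref{relation} are equal, and
\begin{equation}\label{step}
\nu_{\g'}(y,t,X)=C\cdot\nu_\g(y+\e\l,\,t-2\e,\,\co(c)).
\end{equation}
Here $C>0$ is the same for $\pi$ and for $\mu$. In situation (a), \eqref{step} holds for every system, by \eqref{add}.

\begin{Lemma}\label{propagate}
A system on $[a,b)$ which vanishes at level $a$, and is nilpotent on $(a,b)$, is zero.
\end{Lemma}

\begin{proof}
Suppose that it vanishes at level $t$. Some compact subset of an apartment meets every $G_\g$-orbit in $\cB(\g)$, so \eqref{add} shows that it vanishes on $[t,t+\e)$ for some $\e>0$. If it vanishes on $[a,t)$, with $a<t<b$, then it vanishes at level $t$ by \eqref{step}.
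\end{proof}

\subsection{Nilpotent systems}

For a nilpotent $G_\g$-orbit $\cO$ in $\fb$, put $\nu_\cO(y,s,X)=\mu_\cO(\xi^{-1}X)$. Thus $\nu_\cO(y,s,\co(c))=\mu_\cO(\pr(c+\fg_{-s+}(y)))$. This is a nilpotent system on $\mathbb R$.

A \emph{Dynkin pair} $(n,\l)$ consists of a self-dual $\mathbb Z$-grading $\l$ of $V$ by $E$-submodules and an element $n\in\fb$ of degree $2$ such that each $n^a:V(-a)\to V(a)$ is bijective. By the theory of $\mathfrak{sl}_2$-triples, Dynkin pairs up to conjugacy correspond to nilpotent orbits. A point $y\in\cB(\g)$ is \emph{fitted} to $(n,\l)$ at level $s$ if it is split by $\l$, $n\in\fb_{-s}(y)$, and the reduction $n_y$ of $n$ gives bijections $n_y^a:\sV_y(-a)\to\sV_y(a)$. We then call $(y,s,n_y)$ a \emph{fitted test}.

Fitted points exist. Choose on each $V(1-k)\cap\ker n^k$ a valuation $\omega$ which is self-dual for the form $h(v,n^{k-1}w)$, and give $n^jv$ the valuation
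\begin{equation}\label{fitted}
\omega(v)+s\big(\tfrac{k-1}2-j\big).
\end{equation}
They form a convex set, because the valuation of $\det(n^a:V(-a)\to V(a))$ is an affine function along a segment. Note also that, if $y$ is fitted to $n$ at level $s$, it is fitted to the conjugate $\varpi^{2k}n$ at level $s-2k$.

The next result is modelled on \cite{BM,De}, where $p$ is large.

\begin{Proposition}\label{nilp}
A nilpotent system on an open interval is a linear combination of the $\nu_\cO$, in a unique way. The coefficients are determined by its values on one fitted test for each orbit, all of the same level.
\end{Proposition}

\begin{proof}
For a nilpotent operator $R$, put $\rho(R)=\sum_k\operatorname{rank}R^k$, over $F$ or $\sF$. We use the following remark, both for $V$ filtered by $y$ and for $\sV_y$ with a finite self-dual filtration.

$(*)$ \emph{If a skew nilpotent $E$-linear (or $\gr E$-linear) operator $R$ induces $R_0$ on the graded module, then $\rho(R)\ge\rho(R_0)$. Any two such $R$ with $\rho(R)=\rho(R_0)$ are conjugate by a linear isometry.}

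Indeed $\gr(\ker R^k)\subset\ker R_0^k$, with equality for all $k$ exactly when $\rho(R)=\rho(R_0)$. In that case the generators of the Jordan strings of $R_0$ lift to generators of Jordan strings of $R$. Matching the lifts for the two operators gives an automorphism congruent to $1$, which we correct.

Fix a level $s$ and, for each orbit, a Dynkin pair $(n,\l)$ and a fitted test $(y,s,n_y)$. We have $\rho(n_y)=\rho(n)$. By $(*)$, the coset $n_y$ meets the orbit of $n$ and otherwise only nilpotent orbits with larger $\rho$. Multiplication by $\xi$ permutes the orbits. So the matrix of values of the $\nu_\cO$ on these tests is triangular, with positive diagonal, and a unique combination of the $\nu_\cO$ agrees with our system on them. Let $\Delta$ be the difference.

We prove that $\Delta(y,s,X)=0$ by descending induction on $\rho(X)$. By Proposition~\ref{descent}, we can assume that $X$ is homogeneous of degree $2$. Lifting it, and conjugating, we can assume that $X=n_y$ with $y$ fitted to one of the chosen pairs. Join $y$ to the chosen fitted point by a segment. If $y_1$ is on the segment and $y_2$ is on it and close to $y_1$, then $\Delta(y_2,s,n_{y_2})=\sum\Delta(y_1,s,X_1)$ by \eqref{add}. Each $X_1$ induces $n_{y_2}$ on the graded module of the filtration of $\sV_{y_1}$ defined by $y_2$. By $(*)$ and induction, the sum is a positive multiple of $\Delta(y_1,s,n_{y_1})$; here we use that isometries of $\sV_{y_1}$ lift to $G_\g$ (\S\ref{A2}). So vanishing is locally constant along the segment, and $\Delta=0$ at level $s$.

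By Lemma~\ref{propagate}, $\Delta$ vanishes at all higher levels. Hence the coefficients do not depend on $s$.
\end{proof}

\begin{Proposition}\label{orbital}
For $\g=\b$ and $\mu=\mu_{\b+\cO}$, we have $\nu^\mu_\b=D^{-1/2}\nu_\cO$ on $(-\infty,r(\b))$.
\end{Proposition}

\begin{proof}
Both sides are nilpotent systems, by Lemma~\ref{support} and Proposition~\ref{descent}(i). So it is enough to compare them on finitely many tests $(y,s-2k,\varpi^{2k}X)$, with $k$ as large as we wish.

The map $\Phi(z,b)=\Ad(\exp z)(\b+b)-\b$ is an analytic isomorphism between neighbourhoods of $0$ in $\fm\times\fb$ and $\fg$, with differential $\Phi_0(z,b)=[z,\b]+b$. By the Jordan decomposition, it carries $D^{1/2}dz\otimes\mu_\cO$ to the translate of $\mu_{\b+\cO}$, near $0$. For $k$ large, the set $\varpi^{2k}(c+\fg_{-s+}(y))$ has the same inverse image under $\Phi$ and $\Phi_0$. Renaming $s-2k$ and $\varpi^{2k}c$ as $s$ and $c$, we get
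$$
\mu(\b+c+\fg_{-s+})=D^{1/2}\cdot D^{-1}\vol(\fg_{-s+}\cap\fm)\cdot\mu_\cO\big(\pr(c+\fg_{-s+})\big).
$$
By Lemma~\ref{trace} with $K=\fg_s$, and by (V), the left-hand side is $\vol(\fg_{-s+}\cap\fm)\,\nu_\b^\mu(y,s,\co(c))$.
\end{proof}

\subsection{Proof of (i) and (ii)}

We use the notation of \S\ref{supports}. By Lemma~\ref{support} and Propositions~\ref{descent}(i) and~\ref{nilp}, there are unique constants $a_\cO$ with
\begin{equation}\label{bottom}
\nu^\pi_d=D^{-1/2}\sum_\cO a_\cO\nu_\cO\qquad\text{on }(0,r_d).
\end{equation}
By (F4) and (V) we have $\vol B_{0+}/\vol H^1=D\vol J^1/\vol B_{0+}$, that is, $\dim\eta_y\cdot\vol H^1/\vol B_{0+}=D^{-1/2}$. For $s<r_d/2$ we have $H^1=B_{0+}H_s$. So Lemma~\ref{trace}, with $K=H_s$, turns \eqref{bottom} into (i).

Put $\mu=\sum a_\cO\mu_{\b+\cO}$ and $\Delta_j=\nu_j^\pi-\nu_j^\mu$. By Proposition~\ref{orbital}, $\Delta_d$ vanishes on $(0,r_d)$. Suppose that $\Delta_{j+1}$ vanishes on $(r_{j+2},r_{j+1})$. A test of level $r_{j+1}$ on which $\nu_j^\pi$ or $\nu_j^\mu$ is non-zero satisfies the hypothesis of Proposition~\ref{descent}(ii), by Lemma~\ref{support}. So \eqref{step} shows that $\Delta_j$ vanishes at level $r_{j+1}$. On $(r_{j+1},r_j)$ it is nilpotent, by Lemma~\ref{support} again, so it vanishes there by Lemma~\ref{propagate}.

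By induction, $\nu_0^\pi=\nu_0^\mu$ on $(r_1,\infty)$. For fixed $y$ and large $s$, integrating the two local expansions over $\fg_s(y)$ gives
\begin{equation}\label{top}
\nu_0^\pi(y,s,X)=\sum_{\cO'}c_{\cO'}(\pi)\mu_{\cO'}(X),\qquad\nu_0^\mu(y,s,X)=\sum_{\cO'}c_{\cO'}(\mu)\mu_{\cO'}(X),
\end{equation}
where $\cO'$ runs over the nilpotent orbits in $\fg$. By scaling, a fixed finite set of points provides fitted tests of arbitrarily large level. So Proposition~\ref{nilp} gives $c_{\cO'}(\pi)=c_{\cO'}(\mu)$ for all $\cO'$, which is (ii). It also shows that \eqref{top} holds for all tests of level $s>r_1$.\qed

\subsection{Proof of (iii)}

We may assume that $\b\neq0$. Let $\mathcal U\subset\pi$ be the space of $\kappa\otimes\sigma$. For $y$ close to $x$, put $\tilde J=B_{0+}(y)J^1(x)$, which contains $J^1(y)$. The quotient $\mathsf U=\tilde J/J^1(x)$ is the unipotent radical of a parabolic subgroup of the reductive quotient, and it is non-trivial if $y\ne x$. The representation $\Ind_{J^1(y)}^{\tilde J}\eta_y$ is $\th_x$-isotypic and induces to the same representation of $P_{0+}(y)$ as $\kappa|\tilde J$. It therefore extends $\eta_x$, and it is $\kappa|\tilde J$ by uniqueness. Hence, for any representation $\zeta$ of $\mathsf U$,
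\begin{equation}\label{kappa}
\Hom_{J^1(y)}(\eta_y\otimes\zeta,\,\mathcal U)=\Hom_{\mathsf U}(\zeta,\sigma).
\end{equation}

Let $e_y$ be the idempotent attached to $\th_y$. We claim that $e_z\,\mathcal U=0$ for every $z\ne x$ in $\cB(\b)$. Take $y\ne x$ close to $x$ on the segment $[x,z]$. Then $e_y\,\mathcal U=0$, by \eqref{kappa} and the cuspidality of $\sigma$. The Iwahori decomposition in the direction of the segment gives $H^1(y)=(H^1(y)\cap H^1(z))(H^1(y)\cap H^1(x))$. So $e_ze_x=e_ze_ye_x$, and the claim follows.

Now $\pi=\sum_gg\,\mathcal U$, and $e_yge_x=0$ unless $g\in J^1(y)G_\b J^1(x)$, by (F5). Hence
$$
e_x\pi=\mathcal U,\qquad e_y\pi=0\quad\text{for }y\notin G_\b x .
$$
In the same way, the $B_{0+}(y)$-fixed vectors of $\pi_0$ afford $\sigma$ for $y=x$, and are zero for $y\notin G_\b x$.

Let $\nu^0(y,s,X)$ be the multiplicity of $\chi_X$ in $\pi_0$. This is a system on $(0,\infty)$. It is nilpotent by Proposition~\ref{descent}(i), since any $\chi_X$ occurring in $\pi_0$ intertwines with the trivial character of $B_s(x)$. As for \eqref{top}, we get $\nu^0=\sum c_\cO(\pi_0)\nu_\cO$. By (i), it remains to show for one small $s$, and all $y$ and $c$, that
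$$
m(H_s(y),\th_y\psi_c)=\dim\eta_y\cdot\nu^0(y,s,\co(c)).
$$

By compactness modulo $G_\b$, for $s$ small every $(y,s)$ is close to some $(y_1,0)$, in the sense of (F2). Then $\th_y\psi_c$ restricts to $\th_{y_1}$ on $H^1(y_1)$, and $\psi_c$ is trivial on $B_{0+}(y_1)$. If $y_1\notin G_\b x$, both sides vanish. So suppose that $y_1=x$. As $J_s/H_s=J^1/H^1$, the left-hand side is $\dim\eta_y\cdot\dim\Hom_{J_s(y)}(\eta_y\otimes\psi_c,\mathcal U)$. Inducing $\eta_y\otimes\psi_c$ to $J^1(y)$ gives $\eta_y\otimes\zeta$, where $\zeta=\Ind_{B_s(y)}^{B_{0+}(y)}\psi_c$. By \eqref{kappa}, the last dimension is the multiplicity of $\psi_c|B_s(y)$ in $\sigma$, which is $\nu^0(y,s,\co(c))$.\qed

\section{Generic and non-generic representations}\label{S5}

\subsection{Wave-front sets and genericity}

In this section $\pi$ and $\pi_0$ are as in \S\ref{cusp}. Theorem~\ref{main} and Lemma~\ref{cone} give at once:

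\begin{Corollary}\label{WF}
For every nilpotent orbit $\cO'$ in $\fg$ we have $c_{\cO'}(\pi)=\sum_\cO c_\cO(\pi_0)\,c_{\cO'}(\mu_{\b+\cO})$. In particular
$$
\WF(\pi)\subset\bigcup_{\cO\subset\WF(\pi_0)}\AC(\b+\cO).
$$
If $G_\b$ is compact, then $\WF(\pi)=\AC(\b)$.
\end{Corollary}

\begin{Corollary}\label{generic}
Let $G=\Sp_{2N}(F)$. Then $\pi$ is generic for $\cO_a$ if and only if there are a regular nilpotent $n\in\fb$, for whose orbit $\pi_0$ is generic, and a vector $v\in V$ such that
$$
h\big(v,(\b+n)^jv\big)=a\,\d_{j,2N-1}\qquad(0\le j\le2N-1).
$$
\end{Corollary}

\begin{proof}
By Lemmas~\ref{cone} and~\ref{kostant}, $c_{\cO_a}(\mu_{\b+\cO})\ge0$, with strict inequality exactly when such a $v$ exists for $n\in\cO$. In that case $v$ is cyclic for $\b+n$, so $\cO$ is regular and $c_\cO(\pi_0)\ge0$. Thus no cancellation occurs in Corollary~\ref{WF}.
\end{proof}

\subsection{The group $\Sp_4(F)$}

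We follow the numbering (I)--(IV) of \cite[\S2.1]{BS}. In cases (I) and (III), $G_\b$ is a compact torus and every non-zero isotropic vector of the quadratic form $Q(v)=h(v,\b v)$ is cyclic. So $\pi$ is generic if and only if $Q$ is isotropic, as in \cite{BS}.

When $Q$ is anisotropic, in case (I), (II) or (III), the group $G_\b$ is compact and we can say which models $\pi$ has. An orbit of type $(2,2)$ is described by the nondegenerate binary form $h(v,nv)$ on $V/\ker n$. The maximal orbits of $\WF(\pi)=\AC(\b)$ are exactly those whose form is the restriction of $Q$ to some Lagrangian plane. Indeed, such a plane gives a contraction as in Lemma~\ref{kostant}, and conversely isometry classes of nondegenerate forms are open.

In case (IV) we have $V=V^1\perp V^2$ and $\b=\b_1\oplus0$, and $G_\b$ is the product of a compact torus and $\SL(V^2)$. Label the orbit of a regular nilpotent $n\in\mathfrak{sl}(V^2)$ by the square class $u$ of the non-zero values of $h(w,nw)$. For $v=v_1+v_2$ and $Y=\b+n$ we have
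$$
h(v,Yv)=Q(v_1)+h(v_2,nv_2),\qquad h(v,Y^3v)=\b_1^2\,Q(v_1).
$$
Corollary~\ref{generic} now gives:

\begin{Corollary}
In case {\rm(IV)}, $\pi$ is generic if and only if $Q|V^1$ represents $-u$ for some class $u$ for which $\pi_0$ is generic.
\end{Corollary}

For example, let $q$ be the order of the residue field and suppose that $\sigma$ has dimension $q-1$. Then $\pi_0$ is generic for both square classes with valuation of a given parity. If $F[\b_1]/F$ is ramified, $Q|V^1$ takes values of both parities, so $\pi$ is generic. This contradicts \cite[Theorem 2.1]{BS}. The step which fails there is the second claim in the proof of the proposition of \S4.3. It has a root subgroup of $\SL(V^2)$ acting trivially on the space of $\eta$, which is impossible when that subgroup acts non-trivially on $J^1/H^1$.

\subsection{A counterexample in $\Sp_6(F)$}

\begin{Proposition}
For every odd $p$, the inclusion in Corollary~\ref{WF} is strict for some supercuspidal representation of $\Sp_6(F)$.
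\end{Proposition}

\begin{proof}
Take $V=V^1\perp V^2$ with $\dim V^2=2$, and $\b=\b_1\oplus0$. Here $\b_1^4=\varpi^{-1}$ and $V^1=F[\b_1]v$, with $h(v,\b^jv)=\d_{j,3}$ for $0\le j\le3$. Then $r(\b)=1/4$ and we can take $\g_0=0$, $\g_1=\b$. Let $x$ be a vertex whose valuation is integral on $V^2$. The two cuspidal representations of $\SL_2(\mathbb F_q)$ of dimension $(q-1)/2$ give representations $\pi_0$ which are each generic for a single class $u$, a unit class. We choose $\sigma$ so that $u$ is the non-square unit class.

\emph{The representation $\pi$ is not generic.} Suppose that $zv+v_2$, with $z\in F[\b_1]$, is a vector as in Corollary~\ref{generic}. Write $\bar zz=\alpha+\alpha'\b_1^2$ with $\alpha,\alpha'\in F$. The equations for $j=3,5,1$ give $\alpha=0$, $\alpha'\ne0$ and $-\alpha'\in u$. As $-\b_1^2$ is a norm for the ramified extension $F[\b_1]/F[\b_1^2]$, a non-square unit of $F$ would be a norm too, which is false.

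\emph{An orbit in $\AC(\b)$.} Choose $e,e'\in V^2$ with $h(e,e')=-\varpi$, and put $w=v+e$ and $w'=\b_1^{-1}v+e'$. The span $L$ of $w,\b w,w'$ is Lagrangian. Split the flag $Fw\subset L\subset w^\perp\subset V$ by a self-dual grading with weights $-3,-1,1,3$. Then $\b$ has degree at most $2$, and its component $n$ of degree $2$ lies in $\AC(\b)$. It has type $(4,2)$, and its two Jordan generators have $h(w,n^3w)=1$ and $h(w',nw')=-\varpi$. Let $\cO'$ be its orbit.

\emph{This orbit is not in $\WF(\pi)$.} Only regular orbits have larger dimension or larger $\rho$ than $\cO'$, and their coefficients vanish. By \eqref{top}, it is enough to show that $\nu_0^\pi$ vanishes on the test fitted to $n$ by \eqref{fitted}, at a level slightly above $1/4$. By \eqref{add}, it is enough to show that $\nu_0^\pi(y,1/4,X)=0$ for all $X$, where $y$ is given by \eqref{fitted} with $s=1/4$. Modulo $\mathbb Z$, the valuations of a basis splitting $y$ are $\pm\frac18,\pm\frac38,\pm\frac38$.

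Suppose that one of these values is non-zero. By Lemma~\ref{support} and \eqref{step}, $y$ is conjugate to some $y_1\in\cB(\b)$, and $\nu_\b^\pi$ is non-zero on tests arbitrarily close to $(y_1,1/4)$. Since $\nu_\b^\pi=D^{-1/2}\nu^0$, the representation $\pi_0$ has non-zero vectors fixed by $B_{1/4+}(y_1)$. The valuations of $y_1$ on $V^1$ are necessarily $\pm\frac18,\pm\frac38$, so those on $V^2$ are $\pm\frac38$. Then $B_{1/4+}(y_1)\cap\SL(V^2)$ is the pro-$p$ radical of the stabilizer of a vertex with half-integral valuations. That vertex is not conjugate to $x$, so $\pi_0$ has no such fixed vectors, a contradiction.
\end{proof}

\section{Appendix: graded hermitian modules}

\subsection{Proof of Lemma~\ref{approx}}\label{A1}

Take a rational $y\in\cA$ and $\g'$ as in (F1). Let $e_k$ be the projector on $W_k$, so that $\bar e_k=e_{-k}$. Put $\fn=\{a\in\fa_{0+}:[\g',a]\in\fa_{-r}\}$, an ideal of the ring $(\fa_0\cap A^{\g'})+\fn$. Since $[\g',e_k]\in\fa_{-r}$ and $r<r(\g')$, (F1) shows that $e_k$ lies in this ring. As $p\ne2$, the classes of the $e_k$ modulo $\fn$ lift to orthogonal idempotents $e_k'\in\fa_0\cap A^{\g'}$ with $\bar e'_k=e'_{-k}$. The element $\sum e_ke_k'\in1+\fn$ conjugates each $e_k'$ to $e_k$, and so does its correction $g$. Then $g\g'g^{-1}$ preserves the $W_k$ and is congruent to $\g'$ modulo $\fa_{-r}$. It serves for all of $\cA$, whose points differ from $y$ by a shift on each $W_k$.\qed

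\subsection{Invariants}\label{A2}

We keep situation (a) or (b). The ring $\sE'=\gr E'$ is a product of graded fields, and $\gr A^{\g'}=\End_{\sE'}(\sV_y)$. Any graded $\sE'$-linear isometry $\sV_y\to\sV_{y'}$ is the reduction of an element of $G_{\g'}$ taking $y$ to $y'$: lift it on a splitting basis to an $E'$-linear map $g$, and replace $g$ by $g(\bar gg)^{-1/2}$.

A test $(y,t,X)$ makes $\sV_y$ a graded hermitian module of finite length over $\sE'[T]$, with $T$ acting as $X$. Such a module $M$ has two \emph{invariants}. The first is its list of composition factors, up to shift. The second is the isometry class of its anisotropic kernel $W^\perp/W$, for $W$ a maximal totally isotropic graded submodule; this is independent of $W$, by the usual proof of Witt's theorem. The invariants do not change when $M$ is replaced by the graded module of a self-dual filtration by submodules, nor when dual pieces of that module are shifted in opposite directions.

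\begin{Lemma}\label{invariants}
If two tests $(y_1,t,X_1)$ and $(y_2,t,X_2)$ have an element $Z$ in common, they have the same invariants.
\end{Lemma}

\begin{proof}
We have $Z\in\fb'_{-t}(y)$ for all $y$ on the segment $[y_1,y_2]$. For $y'$ on the segment and close to $y$, the point $y'$ defines a self-dual filtration of $\sV_y$ stable under $Z$, and $\sV_{y'}$ is its graded module, shifted as above. So the invariants are locally constant along the segment.
\end{proof}

\subsection{The derived element}\label{A3}

\begin{Lemma}\label{derived}
For $y\in\cA$, the subalgebra $\sE'[\d]$ of $\End_\sF(\sV_y)$ is $\sE=\gr E$.
\end{Lemma}

\begin{proof}
Only situation (b) needs a proof. Put $c=\g-\g'\in\fa_{-r}$. We show that the commutant of $\sE'[\d]$ is $\gr A^\g$, using (F1) throughout.

Let $b\in\fa_u\cap A^\g$. Then $[\g',b]=-[c,b]\in\fa_{u-r}$, so $b\equiv b'$ modulo $\fa_{u+}$ for some $b'\in A^{\g'}$. Applying $\co'$ to $[c,b]=-[\g',b]$ gives $[\d,b']\in\fa_{(u-r)+}$.

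Conversely, let $b'\in\fa_u\cap A^{\g'}$ with $[\d,b']\in\fa_{(u-r)+}$. Then $[c,b']\in[\g',a]+\fa_{(u-r)+}$ for some $a\in\fa_{u+}$. So $[\g,b'-a]\in\fa_{(u-r)+}$, and $b'\in A^\g+\fa_{u+}$.

The commutative algebra $\sE'[\d]$ thus commutes with $\gr A^\g=\End_\sE(\sV_y)$, so it lies in $\sE$. It is therefore a product of graded fields, and it equals $\sE$ by the double commutant theorem.
\end{proof}

So $\sE=\sE'[T]/(\varphi)$, with $T$ acting as $\d$, where $\varphi$ is squarefree and is homogeneous on each factor of $\sE'$. This does not depend on $y\in\cA$, since everything preserves the $W_k$. For $k\neq0$, $\gr W_k$ is a simple $\sE$-module. The module $\gr W_0$ is anisotropic, since a non-trivial self-dual grading of it would lift to $W_0$.

\subsection{Proof of Proposition~\ref{descent}}\label{A4}

Part (i) follows from Lemma~\ref{invariants}. Under the hypothesis of (ii), the module $M=(\sV_y,X)$ has the same invariants as $(\sV_{y_0},\d)$. In situation (b) this is Lemma~\ref{invariants}. In situation (a), $M$ has the invariants of $(\sV_y,0)$, as the filtration below shows, and we apply that lemma with $Z=0$.

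In either case $R=\varphi(X)$ is nilpotent. Let $(M^a)$ be its monodromy filtration, the decreasing filtration with $RM^a\subset M^{a+2}$ for which $R^a:\gr^{-a}M\to\gr^aM$ is bijective for all $a\ge0$. It consists of graded submodules, and it is self-dual because $\bar\varphi$ is a unit multiple of $\varphi$.

\emph{Normal form.} The module $\gr M$ is killed by $\varphi$, so it is a hermitian $\sE$-module, and it has the invariants of $\sV_{y_0}$. It is therefore the orthogonal sum of a copy of $\gr W_0$ in $\gr^0M$ and of dual pairs of simple modules, each member of which lies in a single $\gr^aM$. Up to shifts, these pairs match the pairs $\gr W_k\oplus\gr W_{-k}$. So $\gr M$ is isometric to $(\sV_{y_1},\d)$ for some $y_1\in\cA$, with the index $a$ given by a grading $\l$ constant on each $W_k$.

Choose a self-dual $\sE'$-linear splitting of the filtration, and lift the resulting isometry $\sV_y\to\sV_{y_1}$ to $G_{\g'}$. We may thus assume that $y=y_1$ and $X=\d+X_1+X_2+\cdots$, with $X_i$ of degree $i$. Each $M^a/M^{a+2}$ is killed by $\varphi$, hence is semisimple. It follows that $X_1=[\d,z]$ for some $z$ of degree $1$, which we may take skew. Conjugating by $(1+z/2)(1-z/2)^{-1}$ removes $X_1$. Since $\co'$ respects $\l$ and maps $\fg_{-t}$ onto $\fb'_{-t}$, we can now choose $c$ as required. In situation (a) we have $R=X$, and (iii) is the defining property of the filtration.

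\emph{Conjugacy.} Let $X'$ be skew, with $X'-X$ in degrees at least $3$, and put $R'=\varphi(X')$. Then $R'-R$ is in degrees at least $3$, so $R'$ and $R$ induce the same maps $\gr^aM\to\gr^{a+2}M$. Write $M$ as a direct sum of cyclic modules. Let $v$ be one of the homogeneous generators, with annihilator $\varphi_1^k$, where $\varphi_1$ is a prime factor of $\varphi$.

Then $v\in M^{1-k}$ and $R'^kv\in M^{k+2}=R'^kM^{2-k}$. So there is a homogeneous $v'\in v+M^{2-k}$ killed by $R'^k$. Replace $v'$ by its $\varphi_1$-primary component for $X'$, which still lies in $v+M^{2-k}$. The assignments $f(X)v\mapsto f(X')v'$, for $f\in\sE'[T]$, define a graded $\sE'$-linear map $g$ with $gX=X'g$ and $(g-1)M^a\subset M^{a+1}$ for all $a$. Its correction is an isometry conjugating $X$ to $X'$, and it lifts to the stabilizer of $y$ in $G_{\g'}$.\qed

\end{document}
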